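\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\V}{|\!|\!|}
\newcommand{\La}{\langle\!\langle}
\newcommand{\Ra}{\rangle\!\rangle}

\begin{document}

\title[Incompressible limit in $d=2$]{Incompressible limit of the
asymmetric exclusion process in $d=2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the asymmetric simple exclusion process in dimension two,
where the Green--Kubo viscosity is infinite. We prove that a density
perturbation of length $N$ and amplitude $(\log N)^{2/3}/N$, observed
at times of order $N^2/(\log N)^{2/3}$, converges to the solution of
the viscous Burgers equation. The jump rates do not depend on $N$.
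\end{abstract}

\maketitle

\section{Introduction}
\label{sec1}

In the planar asymmetric simple exclusion process, particles on $\bb
Z^2$ attempt nearest neighbor jumps, with a bias in the horizontal
direction, and jumps to occupied sites are suppressed. The Bernoulli
product measures are stationary.

In any dimension, on space and time scales of order $N$, the density of
an exclusion process with drift $q$ follows the inviscid Burgers
equation \cite{r}. The Navier--Stokes equation of the model,
\begin{equation}
\label{ns}
\partial_t\rho+q\cdot\nabla[\rho(1-\rho)]
\;=\;N^{-1}\,\nabla\cdot\big(a(\rho)\nabla\rho\big)\;,
\end{equation}
is meant to describe the next order. Landim, Sued and Valle \cite{lsv}
review three ways of turning (\ref{ns}) into a theorem.

\smallskip
\noindent{\bf (a) The incompressible limit.} A small perturbation of a
constant density, followed for a long time in a moving frame, solves
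the viscous Burgers equation.

\smallskip
\noindent{\bf (b) The first order correction.} On the Euler time scale,
(\ref{ns}) gives the mean density up to an error $o(N^{-1})$.

\smallskip
\noindent{\bf (c) The long time behaviour.} A profile which does not
vary along $q$ evolves by a nonlinear heat equation on the time scale
$N^2$.

\smallskip
For $d\ge3$ these statements were proved in \cite{emy}, \cite{loy} and
\cite{lsv} respectively. The proofs need the Green--Kubo integral which
defines $a$ to converge \cite{ly}.

For $d=2$ this integral diverges in the direction of the drift, so that
(a) and (b) lose their meaning. Van Beijeren, Kutner and Spohn
\cite{bks} predicted that the diffusivity at time $t$ grows as $(\log
t)^{2/3}$. The divergence was proved in \cite{lqsy} and the exponent in
\cite{y2}. Recently Moulard \cite{mo}, following the work \cite{cmt} on
the stochastic Burgers equation, obtained the exact asymptotics and an
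invariance principle for the density fluctuations. These results
concern the equilibrium state. They do not tell whether the diverging
coefficient acts as a viscosity in a nonlinear equation, that is,
whether the planar model has a Navier--Stokes regime. To our knowledge,
the viscous Burgers equation has been derived from planar exclusion
only when the asymmetry vanishes with $N$ \cite{jlt}, and the viscosity
is then that of the symmetric jumps.

We prove here that (a) holds in $d=2$, for fixed rates, after a
logarithmic change of scales. Let $D_N\sim c_*(\log N)^{2/3}$ be the
Green--Kubo integral cut off at time $N^2$. In a time $T$, the
nonlinearity displaces a perturbation of amplitude $\varepsilon$ by
$\varepsilon T$, and the viscosity spreads it over $\sqrt{D_NT}$. Both
lengths equal $N$ when $T=N^2/D_N$ and $\varepsilon=D_N/N$. On these
scales we obtain the viscous Burgers equation, for all smooth data and
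all times. The initial state has relative entropy at least of order
$\log N$ with respect to equilibrium, so convergence in law in
equilibrium gives no information about it. We treat the standard model
of \cite{lqsy,y2}, with arbitrary bias and density. Other jump laws and
the planar version of (b) are not addressed.

The proof is a discrete time version of Yau's relative entropy method
\cite{y1}. It uses the duality of \cite{ly} and the flows of Jara and
Menezes \cite{jm}. The main new tool is a bound, uniform in the degree,
on the commutator of the dual generator with a function of the smallest
rectangle containing the dual particles. Combined with Widman's hole
filling argument \cite{w}, it solves the fluctuation--dissipation
equation for the short range part of the current, with an error smaller
than any power of $1/\log N$. Combined with weighted energy estimates
as in \cite{da}, it shows that information spreads almost diffusively
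around the characteristics. These two facts allow us to use the
equilibrium estimate far from equilibrium, one square at a time.

\section{Notation and Results}
\label{sec2}

Fix $0<\gamma\le1$ and let $p(\pm e_1)=1\pm\gamma$, $p(\pm e_2)=1$. On
$\bb Z^2$ or on a discrete torus, the process $\eta_t$ has generator
$$
(Lf)(\eta)\;=\;\sum_x\sum_{|y|=1}p(y)\,\eta(x)\,[1-\eta(x+y)]\,
[f(\sigma^{x,x+y}\eta)-f(\eta)]\;,
$$
where $\sigma^{x,x+y}$ exchanges two occupation variables. Fix
$0<\alpha<1$. Let $\nu$ be the Bernoulli measure of density $\alpha$
and $\bb P_\nu$ the law of the stationary process. We write
$\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and
the norm of $L^2(\nu)$. The adjoint $L^*$ is obtained by changing the
sign of $\gamma$, and $P_t$, $P_t^*$ are the two semigroups. Set
$$
\chi=\alpha(1-\alpha)\;,\quad v=2\gamma(1-2\alpha)\;,\quad
\beta=2\gamma\sqrt\chi\;,\quad
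\xi_x=\frac{\eta(x)-\alpha}{\sqrt\chi}\;\cdot
$$

The viscosity at scale $N$ is defined through the process on $\bb Z^2$:
\begin{equation}
\label{gk}
D_N\;=\;1+\beta^2\int_0^\infty e^{-t/N^2}\sum_{x\in\bb Z^2}
\langle\xi_x\xi_{x+e_1},P_t(\xi_0\xi_{e_1})\rangle\,dt\;.
\end{equation}
If $X_t$ is the horizontal displacement of a second class particle,
then $2N^4D_N=\int_0^\infty e^{-t/N^2}\,{\rm Var}(X_t)\,dt$, see
\cite{lqsy}. By Theorem 1.2 of \cite{mo}, ${\rm Var}(X_t)/[t(\log
t)^{2/3}]$ has a finite positive limit. Hence $D_N\sim c_*(\log
N)^{2/3}$ for a constant $c_*=c_*(\alpha,\gamma)>0$. All we use of this
result is that, for $N$ large,
\begin{equation}
\label{input}
(\log N)^{3/5}\;\le\;D_N\;\le\;\log N\;.
\end{equation}
For $\gamma=1$ and $\alpha=1/2$ these bounds already follow from
\cite{y2}.

Let
$$
T_N\;=\;N^2/D_N\;,\qquad\varepsilon_N\;=\;D_N/N\;.
$$
We run the process on $\bb T_N=(\bb Z/N\bb Z)\times(\bb Z/N'\bb Z)$,
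where $N'\le N$ and
$$
\lim_{N\to\infty}T_N/(N')^2\;=\;\kappa\;\in\;[0,\infty)\;.
$$
The square torus gives $\kappa=0$. The vertical diffusion is visible
when $N'$ is of order $N(\log N)^{-1/3}$. Fix a smooth function $m_0$
on the unit torus $\bb T^2$ and let $m$ be the solution of
\begin{equation}
\label{burgers}
\left\{
\begin{array}{l}
\partial_tm\;=\;2\gamma\,\partial_{u_1}(m^2)+\partial_{u_1}^2m
+\kappa\,\partial_{u_2}^2m\;,\\[2pt]
m(0,\cdot)\;=\;m_0\;.
\end{array}
\right.
\end{equation}
It is smooth for all times. (For $\kappa=0$ this is a smooth family of
one-dimensional viscous Burgers equations.) The macroscopic position of
the site $x$ in the moving frame is
$u_t(x)=\big((x_1-vtT_N)/N,\,x_2/N'\big)$. Denote by $\nu^N_t$ the
product measure with marginals
$$
\nu^N_t\{\eta(x)=1\}\;=\;\alpha+\varepsilon_N\,m(t,u_t(x))\;.
$$

\begin{theorem}
\label{main}
Start the process from $\nu_0^N$. For every $t\ge0$ and every
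continuous function $G:\bb T^2\to\bb R$,
$$
\frac1{\varepsilon_NNN'}\sum_{x\in\bb T_N}G(u_t(x))\,
[\eta_{tT_N}(x)-\alpha]\;\longrightarrow\;
\int_{\bb T^2}G(u)\,m(t,u)\,du
$$
in probability, where $m$ solves {\rm(\ref{burgers})}.
\end{theorem}

We deduce this from an entropy bound. The relative entropy
$H(\nu_0^N|\nu)$ is of order $\varepsilon_N^2NN'$, a quantity which is
bounded below by $cD_N^{3/2}$ and thus diverges.

\begin{theorem}
\label{entropy}
For every $t\ge0$,
$$
H\big(\nu_0^NP_{tT_N}\,\big|\,\nu_t^N\big)\;=\;
o(\varepsilon_N^2NN')\;.
$$
\end{theorem}

Indeed, if $H$ denotes this entropy, the entropy inequality and
Hoeffding's bound show that $\sum_xG(u_t(x))[\eta_{tT_N}(x)-
\nu_t^N\{\eta(x)=1\}]$ has first absolute moment at most
$C\sqrt{NN'(H+1)}=o(\varepsilon_NNN')$. This gives Theorem \ref{main}.

The proof shows that $D_N$ may be replaced by any equivalent sequence,
such as $c_*(\log N)^{2/3}$. Theorem \ref{main} also holds for every
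initial law whose entropy with respect to $\nu_0^N$ is
$o(\varepsilon_N^2NN')$. By Marton's inequality \cite{ma}, such a law
can be coupled to $\nu_0^N$ with $o(\varepsilon_NNN')$ discrepancies on
average, and the basic coupling creates no new ones.

\section{Relative entropy estimates}
\label{sec3}

We drop the index $N$ from $D$, $T$, $\varepsilon$ and take $N$ large.
Constants $C$, $c>0$ do not depend on $N$, and all estimates are
uniform for times in $[0,CT]$. Let
$$
\Lambda=\log N\;,\quad K=\exp(\Lambda^{1/40})\;,\quad
\delta=\varepsilon/\sqrt\chi\;,\quad
\mc H=\delta^2NN'=\frac{NN'D}{\chi T}\;\le\;C\Lambda^2\;.
$$
Note that $K$ exceeds every power of $\Lambda$. We choose powers of two
$\ell\ll r\ll R\ll M\ll N'$, each within a factor $2$ of the value
indicated, and a time step $\tau$:
\begin{equation}
\label{scales}
\ell\approx Ne^{-\Lambda^{11/20}},\quad r\approx NK^{-9},\quad
R\approx NK^{-1},\quad M\approx ND^{-3/4},\quad
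\tau=R^2\Lambda^{-9}\;.
\end{equation}

A random variable is \emph{negligible} if its norm in $L^2(\bb P_\nu)$
is at most $e^{-c\Lambda^3}$. We write $Z\prec z$ if $Z$ is the sum of
a negligible variable and a variable bounded by $\Lambda^Cz$. This
relation is preserved by conditional expectations. When $|Z|\le N^C$ it
follows from $\bb P_\nu(|Z|>\Lambda^Cz)\le e^{-c\Lambda^3}$. We use it
for numbers as well. For instance $\tau/T\prec K^{-2}$ and $T/\tau\prec
K^2$.

For a bond $b=(x,y)$ of the lattice let
$\nabla_bf=f\circ\sigma^{x,y}-f$. The Dirichlet form is $\mc
E(f)=\langle f,-Lf\rangle=\frac12\sum_b\|\nabla_bf\|^2$. For $a:\bb
T_N\to\bb R$, let $|a|_p$ be the norm in $\ell^p$ and
$$
Y(a)=\sum_xa(x)\,\xi_x\;,\qquad
W_k(a)=\sum_xa(x)\,\xi_x\,\frac1{k^2}\sum_{y\in Q_k}\xi_{x+y}\;,
$$
where $Q_k=\{1,\dots,k\}\times\{0,\dots,k-1\}$. Note that
$Q_1=\{e_1\}$.

Let $\mu_s=\nu_0^NP_s=f_s\,\nu$. Contractivity in $L^2$ and the usual
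entropy production bound \cite[Appendix 1]{kl} give
\begin{equation}
\label{apriori}
\|f_s\|\le\|f_0\|\le e^{C\mc H}\;,\qquad
H(\mu_s|\nu)+2\int_0^s\mc E(\sqrt{f_u})\,du\;\le\;C\mc H\;.
\end{equation}

Call a measure \emph{sandwiched} if it lies, for the stochastic order,
between the Bernoulli measures of densities
$\alpha\pm\varepsilon\sup|m_0|$. By attractiveness, both $P_t$ and
$P_t^*$ preserve this property. If $\mu$ is sandwiched, then
\begin{equation}
\label{sandwich}
|E_\mu\xi_x|\le C\delta\;,\qquad
E_\mu Y(a)^2\;\le\;C\big(|a|_2^2+\delta^2|a|_1^2\big)\;.
\end{equation}
For the second bound, couple $\eta^-\le\eta\le\eta^+$ with $\eta^\pm$
Bernoulli, and use $|Y(a)(\eta)-Y(a)(\eta^-)|\le
Y(|a|)(\eta^+)-Y(|a|)(\eta^-)$.

To a time interval $I=[t-\tau,t]$ we associate two laws on paths,
$$
\bb P_I=f_{t-\tau}(\eta_{t-\tau})\,\bb P_\nu\;,\qquad
\hat{\bb P}_I=f_t(\eta_t)\,\bb P_\nu\;.
$$
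The first is the law of our process. Under the second, the adjoint
process runs backwards from $\mu_t$. All one-time marginals of both are
sandwiched, and
\begin{equation}
\label{drop}
\mc D_I\;:=\;H(\bb P_I|\hat{\bb P}_I)\;=\;
H(\mu_{t-\tau}|\nu)-H(\mu_t|\nu)\;.
\end{equation}
By (\ref{apriori}) and the Schwarz inequality, a negligible variable
has norm at most $e^{-c\Lambda^3}$ in $L^1(\bb P_I)$ and in
$L^1(\hat{\bb P}_I)$. Errors of this size will be omitted.

We say that $Z$ is a \emph{sum of gradients} if
$Z=\sum_{b=(x,y)}(\xi_y-\xi_x)h_b$, where $|h_b|\le N^C$ and $h_b$ does
not depend on $\eta(x)$, $\eta(y)$. We then write
$\Gamma(Z)=\sum_bh_b^2$.

\begin{lemma}
\label{fk}
Let $Z_s$, $s\in I$, be sums of gradients and $\mc
Z=\int_IZ_s(\eta_s)\,ds$.
\begin{enumerate}
\item[(i)] $\langle\phi,Z_s\rangle^2\le C\mc E(\phi)\,E_\nu\Gamma(Z_s)$
for every $\phi$.
\item[(ii)] If $\Gamma(Z_s)\prec z^2$ for some $z\ge N^{-C}$, then $\mc
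Z\prec z\sqrt\tau$.
\item[(iii)] If $\mc Z\prec K^{-1}$, then for each fixed $\theta\ge1$,
with $C$ independent of $\theta$,
$$
|\hat{\bb E}_I\mc Z|+\hat{\bb E}_I\mc Z^2\;\le\;\frac C\theta\,\mc D_I
+C\theta\,(\bb E_I+\hat{\bb E}_I)\int_I\Gamma(Z_s)(\eta_s)\,ds\;.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
A change of variables gives $\langle\phi,Z_s\rangle=-\frac12\sum_b
E_\nu[(\xi_y-\xi_x)h_b\nabla_b\phi]$, whence (i). Applied to $\phi^2$,
the same identity gives $\theta E_\nu[Z_s\phi^2]\le\mc
E(\phi)+C_0\theta^2E_\nu[\Gamma(Z_s)\phi^2]$ for all real $\theta$. The
Feynman--Kac propagator of the potential $\theta
Z_s-C_0\theta^2\Gamma(Z_s)$ is therefore a contraction of $L^2(\nu)$.
With $X=\theta\mc Z$ and $X'=C_0\theta^2\int_I\Gamma(Z_s)ds$, this
reads
\begin{equation}
\label{contraction}
\bb E_\nu\big[\phi(\eta_{t-\tau})\,e^{X-X'}\,\psi(\eta_t)\big]\;\le\;
\|\phi\|\,\|\psi\|\;.
\end{equation}
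Taking $\phi=\psi=1$ and $\theta=\pm1/(z\sqrt\tau)$ proves (ii).

For (iii), let $F=\sqrt{f_{t-\tau}(\eta_{t-\tau})}$ and
$G=\sqrt{f_t(\eta_t)}$. The entropy dominates the squared Hellinger
distance, so $2-2\bb E_\nu[FG]=\bb E_\nu(F-G)^2\le\mc D_I$. Suppose
that $|X|\le1$. Since $G\le\sqrt{FG}+|F-G|$,
\begin{align*}
G^2\Big(X+\frac{X^2}{16}\Big)\;&\le\;FG\Big(X+\frac{X^2}4\Big)
+4(F-G)^2\\
&\le\;FG\,(e^{X-X'}-1)+3FG\,X'+4(F-G)^2\;.
\end{align*}
The event $|X|>1$ has negligible probability. Take expectations, and
use (\ref{contraction}) and $2FG\le F^2+G^2$. We get $\hat{\bb
E}_I[X+X^2/16]\le5\mc D_I+2(\bb E_I+\hat{\bb E}_I)X'$. It remains to
use both signs of $\theta$.
\end{proof}

Sums of gradients are produced by flows, as in \cite{jm}. If $k<k'$ are
powers of two, there is a function $\Phi$ on the bonds of $Q_{k'}$ such
that, for every $\phi:Q_{k'}\to\bb R$,
\begin{equation}
\label{flow}
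\begin{gathered}
\frac1{k^2}\sum_{Q_k}\phi-\frac1{k'^2}\sum_{Q_{k'}}\phi\;=\;
\sum_{b=(x,y)}\Phi(b)\,[\phi(y)-\phi(x)]\;,\\
\sum_b\Phi(b)^2\le C\log(k'/k)\;,\qquad\sum_b|\Phi(b)|\le Ck'\;.
\end{gathered}
\end{equation}
Indeed, $Q_{2k}$ consists of four translates of $Q_k$, and translating
one step at a time gives $|\Phi|\le C/k$ when $k'=2k$. Adding these
flows gives $|\Phi(b)|\le C/(k+|x|)$ in general. In particular, for
every power of two $k\le N$,
\begin{equation}
\label{point}
\phi(e_1)^2\;\le\;C\Lambda\sum_{(x,y)\subset Q_k}[\phi(y)-\phi(x)]^2
+\frac2{k^2}\sum_{Q_k}\phi^2\;.
\end{equation}

\begin{lemma}
\label{quadratic}
Let $|a|_\infty\le1$.
\begin{enumerate}
\item[(i)] For powers of two $k<k'\le M$, $W_k(a)-W_{k'}(a)$ is a sum
of gradients with $h_b\prec1$. Moreover, $h_b=0$ if $b$ is at distance
more than $2k'$ from the support of $a$.
\item[(ii)] $E_\mu\Gamma(W_\ell(a)-W_M(a))=o(\mc HT)$, uniformly over
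sandwiched measures $\mu$.
\item[(iii)] $W_M(a)\prec1$. If $\widetilde W_M(a)$ is obtained from
$W_M(a)$ by centering each $\xi_x$ with respect to a product measure
$\tilde\nu$, then $E_\mu\widetilde W_M(a)\le CH(\mu|\tilde\nu)+o(\mc
H)$ for every $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{flow}) we may take $h_b=\sum_za(z)\Phi(b-z)\xi_z$. The ends of
$b$ do not appear in this sum because $0\notin Q_{k'}$. Hoeffding's
inequality gives (i). By (\ref{sandwich}) and (\ref{input}),
$$
E_\mu h_b^2\;\le\;C\{\log(M/\ell)+\delta^2M^2\}\;\le\;
C\{\Lambda^{11/20}+D^{1/2}\}\;=\;o(D)\;,
$$
which is (ii). The matrix of the quadratic form $W_M(a)$ has zero
diagonal, operator norm at most $1$, and squared Hilbert--Schmidt norm
at most $NN'/M^2=o(\mc H)$. By the Hanson--Wright bound \cite{rv},
$\log E_{\tilde\nu}\exp\{\pm c\widetilde W_M(a)\}\le CNN'/M^2$. Now
(iii) follows from Markov's inequality and the entropy inequality.
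\end{proof}

\section{Proof of Theorem \ref{entropy}}
\label{sec4}

Let
$$
g_s(x)=\delta\,m(s/T,u_{s/T}(x))\;,\quad Y_s=Y(g_s)(\eta_s)\;,\quad
H_N(s)=H(\mu_s|\nu^N_{s/T})\;.
$$
The density of $\nu_{s/T}^N$ with respect to $\nu$ is
$\prod_x(1+g_s(x)\xi_x)$. Since $\xi_x^2-1$ is a multiple of $\xi_x$,
an expansion of the logarithm and (\ref{sandwich}) give
\begin{equation}
\label{split}
H_N(s)\;=\;H(\mu_s|\nu)-E_{\mu_s}Y(g_s)+\tfrac12|g_s|_2^2+o(\mc H)\;.
\end{equation}

Denote by $\nabla_j$ the forward difference and by $\Delta_j$ the
second difference in the direction $e_j$, and let
$\nabla^cg(x)=\frac12[g(x+e_1)-g(x-e_1)]$. A direct computation gives
$L^*Y(g)=Y(\Delta_1g+\Delta_2g-v\nabla^cg)+\beta W_1(\nabla_1g)$. Given
a number $\hat D$, we may therefore write
\begin{equation}
\label{decomp}
(\partial_s-L^*)Y(g_s)\;=\;F_s-V(\nabla_1g_s)-Z_s\;,
\end{equation}
where
\begin{align*}
F_s\;&=\;Y\big(\partial_sg_s+v\nabla^cg_s-\hat D\Delta_1g_s
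-\Delta_2g_s\big)-\beta W_M(\nabla_1g_s)\;,\\
V(a)\;&=\;\beta\,[W_1(a)-W_\ell(a)]
+(\hat D-1)\sum_xa(x)\,(\xi_{x+e_1}-\xi_x)\;,\\
Z_s\;&=\;\beta\,[W_\ell(\nabla_1g_s)-W_M(\nabla_1g_s)]\;.
\end{align*}
Thus the current is cut in three parts. The scales below $\ell$ produce
the viscosity, those between $\ell$ and $M$ contribute nothing, and
those above $M$ produce the nonlinear term. The first of these
assertions is the content of the next result. It is proved in Section
\ref{sec6}, as is the following one.

\begin{proposition}
\label{replacement}
There exists $\hat D=D(1+o(1))$ such that the function
$U_t=\int_{t-\tau}^tP^*_{t-s}V(\nabla_1g_s)\,ds$ satisfies
$$
\|U_t\|\prec K^{-8}\;,\qquad
E_{\mu_t}|U_t|\;\prec\;K^{-3}+K^{-2}\,\tau\,\mc E(\sqrt{f_t})\;.
$$
\end{proposition}

\begin{proposition}
\label{variance}
Let $\Sigma_t(\eta)$ be the variance of $Y_{t-\tau}$ under $\bb P_\nu$
given $\eta_t=\eta$. Then $E_{\mu_t}\Sigma_t-E_\nu\Sigma_t\prec
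K^{-3}$.
\end{proposition}

\noindent{\bf Step 1. Discretization of time.} We have
$|\nabla_1g_s|_\infty\le C/T$ and $|\nabla_2g_s|_\infty\prec N^{-2}$.
By Lemmas \ref{fk} and \ref{quadratic}, $F_s\prec T^{-1}$, and the time
integrals of $V(\nabla_1g_s)$ and of $Z_s$ over an interval of length
at most $\tau$ are $\prec K^{-1}$. In particular $U_t\prec K^{-1}$. An
increment of $Y_s$ differs from the integral of (\ref{decomp}) by a
martingale of the reversed process. This martingale has jumps of size
$\prec N^{-2}$, which occur at rate at most $4N^2$. The exponential
martingale inequality now gives
\begin{equation}
\label{increment}
Y_t-Y_s\;\prec\;K^{-1}\qquad\text{for }|t-s|\le\tau\;.
\end{equation}

By (\ref{apriori}) there exists $t_0\in[0,\tau]$ such that the times
$t_i=t_0+i\tau$ satisfy $\tau\sum_i\mc E(\sqrt{f_{t_i}})\le C\mc H$. An
index $i$ refers to the interval $I_i=[t_{i-1},t_i]$. Sums over $i$ run
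from $1$ to any $n\le CT/\tau$, so they have $\prec K^2$ terms. By
(\ref{drop}) and Proposition \ref{replacement},
\begin{equation}
\label{sums}
\sum_i\mc D_i\le C\mc H\;,\qquad
\sum_iE_{\mu_{t_i}}\big[\,|U_{t_i}|+U_{t_i}^2\big]\;\prec\;K^{-1}\;.
\end{equation}
Let $\mc Z_i=\int_{I_i}Z_s(\eta_s)ds$. Lemma \ref{quadratic} gives
$E_\mu\Gamma(Z_s)=o(\mc H/T)$ for sandwiched $\mu$. Since $\theta$ is
arbitrary in Lemma \ref{fk} (iii),
\begin{equation}
\label{middle}
\sum_i\big\{|\hat{\bb E}_i\mc Z_i|+\hat{\bb E}_i\mc Z_i^2\big\}
\;=\;o(\mc H)\;.
\end{equation}

Let $J_i=Y_{t_i}-Y_{t_{i-1}}$. Apply the inequality $\bb E_i\phi\le\mc
D_i+\hat{\bb E}_i[e^\phi-1]$ with $\phi$ equal to $-J_i$ truncated at
the level $\Lambda^CK^{-1}$. By (\ref{increment}),
$$
-\mc D_i-\bb E_iJ_i\;\le\;-\hat{\bb E}_iJ_i
+\tfrac12\hat{\bb E}_iJ_i^2+\Lambda^CK^{-3}\;.
$$
Summing over $i$ and using (\ref{split}), we obtain
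\begin{equation}
\label{yau}
\begin{aligned}
H_N(t_n)-H_N(t_0)\;\le\;&\sum_i\big\{-\hat{\bb E}_iJ_i
+\tfrac12\hat{\bb E}_iJ_i^2\big\}\\
&+\tfrac12|g_{t_n}|_2^2-\tfrac12|g_{t_0}|_2^2+o(\mc H)\;.
\end{aligned}
\end{equation}

\smallskip
\noindent{\bf Step 2. The mean of $J_i$.} By (\ref{decomp}), the
conditional mean $b_i=\bb E_\nu[J_i|\eta_{t_i}]$ is
\begin{equation}
\label{drift}
b_i\;=\;\bb E_\nu\Big[\int_{I_i}F_s(\eta_s)\,ds-\mc Z_i\,\Big|\,
\eta_{t_i}\Big]-U_{t_i}\;.
\end{equation}
The integral of $F_s$ is $\prec K^{-2}$. By Pinsker's inequality, its
means under $\bb P_i$ and $\hat{\bb P}_i$ differ by $\prec
K^{-2}\sqrt{\mc D_i}$, and these errors add up to $\prec K^{-1}$. Hence
(\ref{sums}) and (\ref{middle}) give
\begin{equation}
\label{mean}
\sum_i\hat{\bb E}_iJ_i=\int_{t_0}^{t_n}E_{\mu_s}F_s\,ds+o(\mc H)\;,
\qquad\sum_i\hat{\bb E}_ib_i^2=o(\mc H)\;.
\end{equation}

\smallskip
\noindent{\bf Step 3. The second moment of $J_i$.} We first compute it
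in equilibrium, starting from
$$
\bb E_\nu J_i^2\;=\;2\,\bb E_\nu[Y_{t_i}b_i]
-|g_{t_i}|_2^2+|g_{t_{i-1}}|_2^2\;.
$$
Let $\mc G_s=\hat D|\nabla_1g_s|_2^2+|\nabla_2g_s|_2^2$, which is
$O(\mc H/T)$. Since $\nabla^c$ is antisymmetric and $W_M$ is orthogonal
to linear functions, $\langle Y(g_s),F_s\rangle=\frac12\partial_s
|g_s|_2^2+\mc G_s$. In the term of (\ref{drift}) which contains $F_s$,
we replace the factor $Y_{t_i}$ by $Y_s$. By (\ref{increment}) the
error is $\prec K^{-3}$. The term which contains $U_{t_i}$ is $\prec
K^{-8}$. For the remaining one, let $\phi_s=P_{t_i-s}Y(g_{t_i})$. Then
$2\int_{I_i}\mc E(\phi_s)ds$ is the mean conditional variance of
$Y_{t_i}$ given $\eta_{t_{i-1}}$, which is at most $\bb E_\nu J_i^2$.
By Lemma \ref{fk} (i),
$$
\big(\bb E_\nu[Y_{t_i}\mc Z_i]\big)^2\;=\;
\Big(\int_{I_i}\langle\phi_s,Z_s\rangle\,ds\Big)^2\;\le\;
o(\mc H\tau/T)\;\bb E_\nu J_i^2\;.
$$
It follows that $\bb E_\nu J_i^2=2\int_{I_i}\mc G_s\,ds+o(\mc
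H\tau/T)$.

Now $\hat{\bb E}_iJ_i^2=E_{\mu_{t_i}}\Sigma_{t_i}+\hat{\bb E}_ib_i^2$
and $E_\nu\Sigma_{t_i}\le\bb E_\nu J_i^2$. Proposition \ref{variance}
and (\ref{mean}) yield
\begin{equation}
\label{second}
\frac12\sum_i\hat{\bb E}_iJ_i^2\;\le\;\int_{t_0}^{t_n}\mc G_s\,ds
+o(\mc H)\;.
\end{equation}

\smallskip
\noindent{\bf Step 4. Conclusion.} Since $\hat D/D\to1$, the energy
identity of (\ref{burgers}) gives
$\frac12|g_{t_n}|_2^2-\frac12|g_{t_0}|_2^2+\int_{t_0}^{t_n}\mc
G_sds=o(\mc H)$. Inserting (\ref{mean}) and (\ref{second}) in
(\ref{yau}), we get
$$
H_N(t_n)-H_N(t_0)\;\le\;-\int_{t_0}^{t_n}E_{\mu_s}F_s\,ds+o(\mc H)\;.
$$
By (\ref{burgers}) and the relation $\beta\delta/N=2\gamma/T$, the
argument of $Y$ in the definition of $F_s$ is $2\beta
g_s\nabla_1g_s+o(\delta/T)$, uniformly in $x$. Center the variables
with respect to $\nu^N_{s/T}$, that is, replace $\xi_x$ by
$\xi_x-g_s(x)$. As $M\ll N'$ and $\int m^2\partial_{u_1}m\,du=0$,
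$$
\widetilde W_M(\nabla_1g_s)\;=\;W_M(\nabla_1g_s)
-Y\big(2g_s\nabla_1g_s+o(\delta/T)\big)+o(\mc H/T)\;.
$$
Therefore, by (\ref{sandwich}) and Lemma \ref{quadratic} (iii),
$$
-E_{\mu_s}F_s\;=\;\beta E_{\mu_s}\widetilde W_M(\nabla_1g_s)
+o(\mc H/T)\;\le\;\frac CT\,H_N(s)+o(\mc H/T)\;.
$$
Finally, (\ref{split}), (\ref{increment}) and the monotonicity of
$H(\mu_s|\nu)$ show that $H_N(t)\le H_N(s)+o(\mc H)$ whenever $s\le
t\le s+\tau$. This takes care of the incomplete intervals at both ends.
As $H_N(0)=0$, we have proved that
$$
H_N(t)\;\le\;o(\mc H)+\frac CT\int_0^tH_N(s)\,ds\;,
$$
and Theorem \ref{entropy} follows from Gronwall's lemma. \qed

\section{Hilbert space of variances}
\label{sec5}

In this section we work on $\bb Z^2$ and solve the
fluctuation--dissipation equation for the short range part of the
current.

\smallskip
\noindent{\bf Duality.} The products $\Psi_A=\prod_{x\in A}\xi_x$ form
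an orthonormal basis of $L^2(\nu)$. We identify a function
$f=\sum_Af(A)\Psi_A$ of mean zero with its coefficients, which are
indexed by the nonempty finite sets. An \emph{edge} is a triple
$e=(B,x,y)$, where $y=x+e_1$ or $y=x+e_2$ and $B$ is a finite set,
possibly empty, which contains neither $x$ nor $y$. Its \emph{ends} are
$B\cup\{x\}$ and $B\cup\{y\}$. For a given edge we abbreviate
$$
f_x=f(B\cup\{x\})\;,\quad f_y=f(B\cup\{y\})\;,\quad
f_{xy}=f(B\cup\{x,y\})\;.
$$
With $\sum'$ denoting the sum over horizontal edges, the decomposition
of the generator by degrees \cite{ly,lqsy} reads
\begin{equation}
\label{dual}
\begin{aligned}
\langle g,L^*f\rangle\;=\;&-\sum_e(g_y-g_x)(f_y-f_x)
-\frac v2\,{\sum_e}'(g_xf_y-g_yf_x)\\
&+\beta\,{\sum_e}'\big\{g_{xy}(f_y-f_x)-f_{xy}(g_y-g_x)\big\}\;.
\end{aligned}
\end{equation}
To check it, note that the antisymmetric part of $L$ is
$\gamma\sum_x[\eta(x)-\eta(x+e_1)]\nabla_{(x,x+e_1)}$. Its term at the
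bond $(x,y)$ sends $\xi_x$ to $\beta\xi_x\xi_y-\frac
v2(\xi_x+\xi_y)-\beta$ and $\xi_y$ to the opposite function. This
identifies the terms which raise the degree or move a point, and
antisymmetry determines the rest.

In particular $\mc E(f)=\sum_e(f_y-f_x)^2$. The matrix (\ref{dual}) has
finitely many nonzero entries in each row and column, so $L^*$ acts on
arbitrary functions of sets. In any finite set, as many points can step
to the right as to the left. Hence the indicator ${\bf 1}_2$ of the
sets with two points satisfies
\begin{equation}
\label{null}
L{\bf 1}_2\;=\;L^*{\bf 1}_2\;=\;0\;.
\end{equation}

\smallskip
\noindent{\bf Invariant functions.} For translation invariant functions
of sets, we define $\La\cdot,\cdot\Ra$, $\V\cdot\V$ and $\bar{\mc E}$
as $\langle\cdot,\cdot\rangle$, $\|\cdot\|$ and $\mc E$, but summing
over translation classes of sets or edges. Finite support is then
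understood modulo translations. If a local function is represented by
the coefficients of the sum of its translates, $\La\cdot,\cdot\Ra$ is
the inner product which appears in (\ref{gk}). Formula (\ref{dual})
holds for classes, and $L^*f$ vanishes on singletons when $f$ is
invariant. Let $w_k$ be the invariant function equal to $k^{-2}$ on the
sets $\{x,x+y\}$, $y\in Q_k$, and to $0$ elsewhere. Set
$$
\mc N_k(f)^2=\mc E(f)+k^{-2}\|f\|^2\;,\qquad
\bar{\mc N}_k(f)^2=\bar{\mc E}(f)+k^{-2}\V f\V^2\;.
$$

\smallskip
\noindent{\bf Weights.} Let $A_j^-$ and $A_j^+$ be the smallest and the
largest $j$-th coordinate of a point of $A$. The \emph{box} and the
\emph{size} of $A$ are
$$
[A]=(A_1^-,A_1^+,A_2^-,A_2^+)\;,\qquad
d(A)=A_1^+-A_1^-+A_2^+-A_2^-\;.
$$
The matrix $L^*$ only connects sets whose boxes differ by at most one
in each coordinate. A \emph{weight of scale $k$} is a function $\omega$
on $\bb R^4$ whose first and second derivatives are bounded by $C/k$
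and $C/k^2$. It acts by multiplication by $\omega([A])$. Let $\omega'$
be its derivative in the direction $(1,1,0,0)$ and
$$
\mc C_\omega f\;=\;L^*(\omega f)-\omega L^*f+v\,\omega'f\;.
$$

The next two lemmas are proved in Section \ref{sec6}. Their constants
do not depend on the number of points of the sets.

\begin{lemma}
\label{commutator}
Let $\omega$ be a weight of scale $k\in[1,N]$. For finitely supported
$f$, $g$,
$$
|\langle g,\mc C_\omega f\rangle|\le\frac{C\sqrt\Lambda}k
\Big\{\|g\|\sqrt{\mc E(f)}+\|f\|\sqrt{\mc E(g)}
+\sqrt{\mc E(f)\mc E(g)}\Big\}+\frac C{k^2}\|f\|\,\|g\|\;.
$$
In particular $|\langle g,\mc C_\omega f\rangle|\le C\sqrt\Lambda\,\mc
N_k(f)\,\mc N_k(g)$. If also $|\omega|\le C$, then $\mc N_k(\omega
f)\le C\mc N_k(f)$ for every $f$, and on the right hand side it is
enough to count the sets whose box is within distance $2$ of the
support of $\omega$, and the edges between them. The same statements
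hold for invariant $f$, $g$, $\omega$, with sums over classes.
\end{lemma}

\begin{lemma}
\label{hardy}
{\rm(i)} For every $f$ and every power of two $k\le N$,
$$
\sum_{|A|\ge2,\ d(A)\le5r}f(A)^2\;\le\;C\Lambda\,r^2\,\mc N_k(f)^2\;,
$$
and likewise for invariant $f$, with sums over classes.

{\rm(ii)} If $f$ is invariant and finitely supported, then for $k\ge1$
$$
\sum_{|A|\ge3,\ d(A)\ge k}\frac{f(A)^2}{d(A)^2}\;\le\;
C\,\bar{\mc E}_{[k,\infty)}(f)\;.
$$
The sum is over classes, and $\bar{\mc E}_J$ is the part of $\bar{\mc
E}$ due to the edges whose two ends have size in $J$.
\end{lemma}

We can now state the main result of this section.

\begin{theorem}
\label{fd}
There is an invariant function $u$, supported on sets with $|A|\ge2$
and $d(A)\le2r$, such that $\bar{\mc N}_r(u)\le C\Lambda$ and such that
$\varrho=w_1-w_\ell+L^*u$ satisfies
\begin{equation}
\label{rest}
|\La\phi,\varrho\Ra|\;\le\;K^{-8}\,\bar{\mc N}_r(\phi)
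\end{equation}
for all finitely supported invariant $\phi$. Moreover,
\begin{equation}
\label{dhat}
\hat D\;:=\;1+\beta^2u(\{0,e_1\})\;=\;D\,(1+o(1))\;.
\end{equation}
\end{theorem}

\begin{proof}
Let $\mc V$ be the finite dimensional space of invariant functions
supported on sets with $|A|\ge2$ and $d(A)\le R$. The form $\bar{\mc
E}$ is positive definite on $\mc V$, so there exists $\psi\in\mc V$
with
\begin{equation}
\label{dirichlet}
\La\phi,\,w_1-w_\ell+L^*\psi\Ra\;=\;0\qquad\text{for all }
\phi\in\mc V\;.
\end{equation}
Taking $\phi=\psi$ and using (\ref{flow}), we get $\bar{\mc E}(\psi)\le
C\Lambda$. We claim that little of this energy is carried by large
sets. Let $E(k)=\bar{\mc E}_{[k,\infty)}(\psi)$.

Fix a smooth nondecreasing function $\varphi$, equal to $0$ on
$(-\infty,1]$ and to $1$ on $[2,\infty)$. For a power of two
$k\in[4\ell,R/4]$, let $\omega_k(A)=\varphi(d(A)/k)$, so that
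$\omega_k'=0$. Let $c_k$ be the mean of $\psi$ over the classes of two
point sets with size in $[k/4,4k]$, and put
$$
\psi_k=\psi-c_k{\bf 1}_2\;,\qquad
a_k=\bar{\mc E}_{[k/4,4k]}(\psi)
+\frac1{k^2}\sum_{k/4\le d(A)\le4k}\psi_k(A)^2\;.
$$
We estimate the contribution of the two point sets to the last sum by
the Poincar\'e inequality in an annulus of $\bb Z^2$, and that of the
other sets by Lemma \ref{hardy} (ii). Summing over powers of two, we
get
\begin{equation}
\label{annuli}
\sum_{k'\ge k}a_{k'}\;\le\;C\,E(k/4)\;.
\end{equation}

The function $\phi=\omega_k^2\psi_k+c_k{\bf 1}_2$ belongs to $\mc V$.
It is constant on the support of $w_1-w_\ell$, hence orthogonal to
$w_1-w_\ell$. By (\ref{dirichlet}) and (\ref{null}),
$\La\omega_k^2\psi_k,L^*\psi_k\Ra=0$. Also, $\omega_k\psi_k$ differs
from a finitely supported function by a multiple of ${\bf 1}_2$. By
(\ref{null}) again,
$$
\bar{\mc E}(\omega_k\psi_k)\;=\;
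-\La\omega_k\psi_k,L^*(\omega_k\psi_k)\Ra\;=\;
-\La\omega_k\psi_k,\mc C_{\omega_k}\psi_k\Ra\;.
$$
Let $\zeta_k$ be a weight of scale $k$ which depends only on the size,
equals $1$ on $[k/2,3k]$ and vanishes outside $[k/3,7k/2]$. The last
expression does not change if both of its arguments are multiplied by
$\zeta_k$. Lemma \ref{commutator} thus gives
\begin{equation}
\label{cacc}
E(2k)\;\le\;\bar{\mc E}(\omega_k\psi_k)\;\le\;C\sqrt\Lambda\,a_k\;.
\end{equation}
Add (\ref{cacc}) over $n$ consecutive powers of two. By (\ref{annuli})
and the monotonicity of $E$, we get $nE(2^nk)\le
C\sqrt\Lambda\,E(k/4)$. Hence $E$ is divided by two every
$C\sqrt\Lambda$ dyadic scales. There are at least $c\Lambda^{11/20}$
such scales between $\ell$ and $r$, so that
\begin{equation}
\label{decay}
a_r\;\le\;C\,E(r/4)\;\le\;C\Lambda\,e^{-c\Lambda^{1/20}}\;\le\;
K^{-20}\;.
\end{equation}

Define $u=(1-\omega_r)\psi_r$. By (\ref{cacc}), $\bar{\mc E}(u)\le
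C\Lambda$. Lemma \ref{hardy} (i) with $k=R$ then gives $\bar{\mc
N}_r(u)\le C\Lambda$. By (\ref{dirichlet}) and (\ref{null}),
$(1-\omega_r)L^*\psi_r=w_\ell-w_1$. Therefore $\varrho=-\mc
C_{\omega_r}\psi_r=-\mc C_{\omega_r}(\zeta_r\psi_r)$, and (\ref{rest})
follows from Lemma \ref{commutator} and (\ref{decay}).

It remains to prove (\ref{dhat}). Let $\lambda=N^{-2}$, and let
$z=(\lambda-L)^{-1}w_1$ in the Hilbert space defined by
$\La\cdot,\cdot\Ra$. By (\ref{gk}), $D=1+\beta^2\La z,w_1\Ra$. The
energy inequality for the resolvent reads $\bar{\mc N}_N(z)^2\le\La
z,w_1\Ra\le CD$. We have
$$
u(\{0,e_1\})\;=\;\La w_1,u\Ra\;=\;\La z,(\lambda-L^*)u\Ra\;=\;
\La z,w_1\Ra+\La z,\,\lambda u-\varrho-w_\ell\Ra\;.
$$
First, $|\La z,\lambda u\Ra|\le C\Lambda(r/N)\bar{\mc N}_N(z)$. Next,
apply (\ref{rest}) to $z$ restricted to $|A|\ge2$ and cut off smoothly
between the sizes $3r$ and $4r$. With Lemma \ref{hardy} (i) this gives
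$|\La z,\varrho\Ra|\le CK^{-8}\sqrt\Lambda\,\bar{\mc N}_N(z)$. Finally,
(\ref{flow}) with $k=\ell$ and $k'$ of order $N$ gives $\La
z,w_\ell\Ra^2\le C\Lambda^{11/20}\bar{\mc N}_N(z)^2$. Altogether $|\hat
D-D|\le C(D\Lambda^{11/20})^{1/2}$, which is $o(D)$ by (\ref{input}).
\end{proof}

This proof explains the choice of $\ell$. The number of dyadic scales
between $\ell$ and $N$ has to be much larger than $\sqrt\Lambda$ for
(\ref{decay}), and much smaller than $D$ for (\ref{dhat}) and Lemma
\ref{quadratic}. There is room for both because $1/2<2/3$.

\section{Technical bounds}
\label{sec6}

We order $\bb Z^2$ lexicographically, the horizontal coordinate first.
The constructions of the first two subsections commute with
translations, so they apply equally to sums over classes.

\subsection{Proof of Lemma \ref{commutator}.}
Call a horizontal edge $(B,x,y)$ a \emph{right edge} if all points of
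$B$ have first coordinate at most $x_1$. Its \emph{outer end} is
$B\cup\{y\}$. This set has $y$ as its only rightmost point, and hence
determines the edge. Left, top and bottom edges and their outer ends
are defined symmetrically. We call all these edges \emph{extreme}. For
an edge which is not extreme, $\omega_x=\omega_y=\omega_{xy}$. A set is
the outer end of at most four edges. Thus, if $f_o$ denotes the value
at the outer end,
\begin{equation}
\label{outer}
\sum_{e\ \rm extreme}f_o^2\;\le\;4\|f\|^2\;,\qquad
\sum_{e\ \rm extreme}(f_x^2+f_y^2)\;\le\;C\{\|f\|^2+\mc E(f)\}\;.
\end{equation}
The bound on $\mc N_k(\omega f)$ follows from the first inequality,
since on an extreme edge $|\omega_yf_y-\omega_xf_x|\le
C|f_y-f_x|+C|f_o|/k$.

We need two trace inequalities. The first is
\begin{equation}
\label{trace1}
\sum_{e\ \rm right}f_{xy}^2\;\le\;C\Lambda\,\mc E(f)
+Ck^{-2}\|f\|^2\;.
\end{equation}
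Starting from $B\cup\{x,y\}$, move $y$ one step to the right, and then
$x$. Each of these two edges determines the initial one, so the total
cost is at most $C\mc E(f)$. We arrive at $B\cup\{y,y+e_1\}$, with $y$
strictly to the right of $B$. Apply (\ref{point}) to the function
$z\mapsto f(B\cup\{y,y+z\})$ on a square $Q_{k'}$ with $k'$ of order
$k$. The set $B\cup\{y,y+z\}$ determines $B$, $y$ and $z$. No set or
edge is therefore counted twice, and (\ref{trace1}) follows.

Let $\mc T$ be the family of sets which are not the outer end of a
right edge. The second inequality is
\begin{equation}
\label{trace2}
\sum_{A\in\mc T}f(A)^2\;\le\;4\,\|f\|\sqrt{\mc E(f)}\;.
\end{equation}
Write $A\in\mc T$ as $B\cup\{z\}$, with $z$ its last point. Then $B$ is
not empty and $z_1-B_1^+\in\{0,1\}$. The sequence
$h_n=f(B\cup\{z+ne_1\})$ vanishes for large $n$, so
$h_0^2\le\sum_{n\ge0}|h_{n+1}-h_n|\,|h_{n+1}+h_n|$. Each set and each
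edge appears for at most two choices of $A$, and (\ref{trace2}) follows
from the Schwarz inequality. By reflection, both inequalities also hold
for left edges.

By (\ref{dual}), $\langle g,L^*(\omega f)-\omega L^*f\rangle$ is equal
to
\begin{align*}
&\sum_e(\omega_y-\omega_x)(g_xf_y-g_yf_x)
\;-\;\frac v2\,{\sum_e}'(\omega_y-\omega_x)(g_xf_y+g_yf_x)\\
&\quad+\;\beta\,{\sum_e}'\Big\{(\omega_{xy}-\omega_x)
(g_{xy}f_x+f_{xy}g_x)-(\omega_{xy}-\omega_y)(g_{xy}f_y+f_{xy}g_y)
\Big\}\;.
\end{align*}
Only extreme edges contribute, and all differences of $\omega$ are
bounded by $C/k$. The first sum obeys the bound of the lemma by
(\ref{outer}), because
$|g_xf_y-g_yf_x|\le|g_o||f_y-f_x|+|f_o||g_y-g_x|$. The third one obeys
it by (\ref{outer}) and (\ref{trace1}).

Consider the second sum. Let $\partial_-\omega$, $\partial_+\omega$ be
the derivatives with respect to $A_1^-$, $A_1^+$, so that
$\omega'=\partial_-\omega+\partial_+\omega$. On an extreme horizontal
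edge,
$$
\omega_y-\omega_x\;=\;{\bf 1}\{e\ {\rm right}\}\,(\partial_+\omega)_y
+{\bf 1}\{e\ {\rm left}\}\,(\partial_-\omega)_x+O(k^{-2})\;.
$$
Moreover, $\frac12(g_xf_y+g_yf_x)$ differs from $g_of_o$ by at most
$|g_o||f_y-f_x|+|f_o||g_y-g_x|$. Up to errors controlled by
(\ref{outer}), the right edges thus contribute $-v\sum_{A\notin\mc
T}(g\,\partial_+\omega\,f)(A)$. By (\ref{trace2}), adding the sets of
$\mc T$ changes this by at most
$$
\frac Ck\,\big(\|f\|\,\|g\|\big)^{1/2}\big(\mc E(f)\mc E(g)\big)^{1/4}
\;\le\;\frac Ck\Big\{\|g\|\sqrt{\mc E(f)}+\|f\|\sqrt{\mc E(g)}\Big\}\;.
$$
The left edges are treated in the same way. The two main terms add up
to $-v\langle g,\omega'f\rangle$, which cancels the last term in the
definition of $\mc C_\omega$. \qed

\subsection{Proof of Lemma \ref{hardy}.}
(i) Write $A=B\cup\{z\}$, with $z$ the last point. Apply (\ref{point})
to $z'\mapsto f(B\cup\{z'\})$ on the square $z+\{0,\dots,k-1\}^2$. Each
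such $z'$ is the last point of $B\cup\{z'\}$, so this set determines
$B$. For a given nonempty $B$ there are at most $Cr^2$ choices of $z$.
This proves (i).

(ii) Let $n=100$. Consider a set $A=B\cup\{y,z\}$ with $B$ nonempty and
$k\le d(A)<2k$, where $y<z$ are the last two points. Choose
$$
a\in5k\big(\{n+1,\dots,2n\}\times\{1,\dots,n\}\big)\;,\qquad
a'\in5k\,\{1,\dots,n\}^2\;.
$$
Move $z$ to $z+a$, going first right and then up. Then move $y$ to
$y+a'$ in the same way. The order of the points is preserved along this
path. The path has at most $Ck$ steps, and the size stays in
$[k,17nk]$. Given $a$, $a'$ and $j$, its $j$-th edge determines $A$.

The final set has size at least $5nk$. It determines $A$, $a$ and $a'$,
because $y$ and $z$ are within distance $2k$ of the last point of $B$.
Averaging over the $n^4$ choices of $(a,a')$, we obtain
$$
\sum_{\substack{|A|\ge3\\k\le d(A)<2k}}\frac{f(A)^2}{d(A)^2}\;\le\;
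\frac{2\cdot17^2}{n^2}\sum_{\substack{|A|\ge3\\5nk\le d(A)\le17nk}}
\frac{f(A)^2}{d(A)^2}\;+\;C\,\bar{\mc E}_{[k,17nk]}(f)\;.
$$
Add these inequalities for $k,2k,4k,\dots$ A class appears at most
three times in the sums on the right, and $6\cdot17^2/n^2<1/2$. These
sums are thus absorbed by the left hand side. \qed

\subsection{Propagation along characteristics.}
Since $R\ll N'$, a square of side at most $CR$ may be regarded as a
subset of either $\bb T_N$ or $\bb Z^2$. For such a square $S$, let
$S_t$ be the square obtained by translating $S$ by $vte_1$ and
enlarging it by $R$ on each side.

\begin{lemma}
\label{local}
Let $\phi$ depend only on the sites of $S$, with $\|\phi\|\le N^C$.
There are functions $\phi_t$, $0\le t\le\tau$, such that $\phi_0=\phi$,
$\|\phi_t\|\le\|\phi\|$, $\phi_t$ depends only on the sites of $S_t$,
and $(\partial_t-L^*)\phi_t$ is negligible. In particular, on the
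torus, $P_t^*\phi-\phi_t$ is negligible.
\end{lemma}

\begin{proof}
We may assume that $\phi$ has mean zero. On $\bb Z^2$, let $\Pi$ be the
conditional expectation given a square of side $CN^2$ which contains a
neighborhood of every $S_t$, and let $\psi_t=e^{t\Pi L^*\Pi}\phi$.
Weights commute with $\Pi$. Let $k=R\Lambda^{-4}$. With $\varphi$ as in
the proof of Theorem \ref{fd}, define $\omega_0=1$ and
$$
\omega_j(t,A)\;=\;\varphi\Big(\frac{A_1^+-S_1^+-vt}k-2j\Big)\;,\qquad
j\ge1\;.
$$
Then $\partial_t\omega_j=-v\omega_j'$, and $\omega_{j-1}=1$ within
distance $k$ of the support of $\omega_j$. Write
$I_j=\|\omega_j\psi_t\|^2$ and $\mc E_j=\mc E(\omega_j\psi_t)$. For
$j\ge1$, by Lemma \ref{commutator},
\begin{align*}
\tfrac12\,\partial_tI_j\;&=\;-\mc E_j
-\langle\omega_j\psi_t,\mc C_{\omega_j}(\omega_{j-1}\psi_t)\rangle\\
&\le\;-\mc E_j+\tfrac14(\mc E_j+\mc E_{j-1})
+C\Lambda k^{-2}(I_j+I_{j-1})\;,
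\end{align*}
while $\frac12\partial_tI_0=-\mc E_0$. Multiply by $2^j$ and sum over
$j$. The total contribution of the Dirichlet forms is nonpositive.
Since $\Lambda k^{-2}\tau=1$, we get $\sum_j2^jI_j\le C\|\phi\|^2$ for
$t\le\tau$. Thus $\omega_{J-1}\psi_t$ is negligible for
$J=\lfloor\Lambda^4/4\rfloor$.

The same argument applies to the three other sides of $S$. Let
$\zeta_t$ be the product of the four weights $1-\omega_J$, and set
$\phi_t=\zeta_t\psi_t$. Then
$$
(\partial_t-L^*)\phi_t\;=\;(\partial_t\zeta_t)\psi_t
+\zeta_tL^*\psi_t-L^*(\zeta_t\psi_t)\;.
$$
This expression involves only the values of $\psi_t$ on sets where one
of the four weights $\omega_{J-1}$ equals $1$. It is negligible because
$L^*\Pi$ has norm at most $N^C$. The last assertion follows from
Duhamel's formula.
\end{proof}

\subsection{Proof of Proposition \ref{replacement}.}
Take $u$, $\varrho$ and $\hat D$ from Theorem \ref{fd}. Using a smooth
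partition of unity of mesh $R$ which moves with velocity $v$, write
$T\nabla_1g_s$ as a sum of $O(K^2)$ functions $a_s$. Each of them is
supported in a moving square of side $CR$ and satisfies
$$
|\partial^ja_s|\le CR^{-j}\quad(j=0,1,2)\;,\qquad
|(\partial_s+v\partial_{x_1})a_s|\le CR^{-2}\;,
$$
where $\partial^j$ stands for the space derivatives of order $j$. Fix
one such function and let $U=\int_{t-\tau}^tP_{t-s}^*V(a_s)\,ds$.

\smallskip
\noindent{\bf Step 1. Equilibrium.} We claim that
\begin{equation}
\label{small}
\|U\|\;\prec\;K^{-8}R^2\;.
\end{equation}
Regard $a=a_s$ as the weight $A\mapsto a(A_1^-,A_2^-)$. Then
$aw_k=W_k(a)$, and $au$ is a local function. Since $u$ and $L^*u$
vanish on singletons, the part of degree one of $\mc C_au$ is that of
$L^*(au)$. By (\ref{dual}), it equals $-\beta
u(\{0,e_1\})\sum_xa(x)(\xi_{x+e_1}-\xi_x)$. Multiplying the definition
of $\varrho$ by $a$, we thus find
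\begin{equation}
\label{fde}
\beta^{-1}V(a_s)\;=\;(\partial_s-L^*)(a_su)
-(\partial_sa_s+va_s')\,u+\mc R_s\;,
\end{equation}
where $\mc R_s$ is the sum of $a\varrho$ and of the part of degree at
least two of $\mc C_au$. As $\V u\V\prec r$, the first two terms of
(\ref{fde}) contribute $\prec Rr$ to $\|U\|$.

Let $\phi$ be a function on the torus. To estimate $\langle\phi,\mc
R_s\rangle$ we may discard the parts of $\phi$ of degree less than two.
Let $\zeta$ be a bounded weight of scale $r$ with the following
properties. It equals $1$ on the sets of size at most $3r$ whose corner
$(A_1^-,A_2^-)$ is within distance $r$ of the support of $a$. It
vanishes unless the size is at most $4r$ and the corner lies in a fixed
square of side $CR$. The proof of Lemma \ref{hardy} (i) with $k=R$,
restricted to the sets near the support of $\zeta$, takes place in a
square of side $CR$. With Lemma \ref{commutator} it gives
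$$
\mc N_r(\zeta\phi)\;\le\;C\sqrt\Lambda\,\mc N_R(\phi)\;,\qquad
\mc N_r(\zeta u)\;\le\;CR\,\bar{\mc N}_r(u)\;,
$$
where $\mc N_R(\phi)$ is computed on the torus. Since $(R/r)a$ is a
weight of scale $r$,
$$
|\langle\phi,\mc C_au\rangle|=|\langle\zeta\phi,\mc C_a(\zeta u)\rangle|
\;\le\;C\sqrt\Lambda\,\frac rR\,\mc N_r(\zeta\phi)\,\mc N_r(\zeta u)
\;\prec\;r\,\mc N_R(\phi)\;.
$$
On the other hand, $\langle\phi,a\varrho\rangle=
\La\bar\phi,\varrho\Ra$, where $\bar\phi$ is the sum of all translates
of $a\zeta\phi$. A translation class has at most $CR^2$ members in the
support of $\zeta$, so $\bar{\mc N}_r(\bar\phi)\le CR\,\mc
N_r(\zeta\phi)$. Using (\ref{rest}), we conclude that $\langle\phi,\mc
R_s\rangle\prec r\,\mc N_R(\phi)$.

If $\|\phi\|=1$, then $\int_0^\tau\mc N_R(P_s\phi)^2ds\le1$. Hence
$\int_{t-\tau}^t\langle P_{t-s}\phi,\mc R_s\rangle ds\prec r\sqrt\tau$,
and (\ref{small}) is proved.

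\smallskip
\noindent{\bf Step 2. Localization.} By Lemma \ref{quadratic} (i),
$\Gamma(V(a_s))\prec R^2$. Lemma \ref{fk} (ii) then gives $U\prec R^2$.
By Lemma \ref{local}, $U$ differs by a negligible function from its
conditional expectation given a square $S$ of side $CR$ around the
support of $a_t$. Truncate this conditional expectation. We obtain a
function $\tilde U$ of the sites of $S$ such that $U-\tilde U$ is
negligible and
\begin{equation}
\label{tilde}
\sup|\tilde U|\prec R^2\;,\qquad\|\tilde U\|\prec K^{-8}R^2\;.
\end{equation}

\smallskip
\noindent{\bf Step 3. Out of equilibrium.} Let $S'$ be the square
concentric with $S$ and twice as large. Let $n$ be the number of
particles in $S'$, $f$ the density of the marginal of $\mu_t$ on $S'$,
and $\mc E_{S'}$ the part of the Dirichlet form due to the bonds of
$S'$. We have
$$
f\;\le\;2E_\nu[f|n]+2\big(\sqrt f-E_\nu[\sqrt f\,|\,n]\big)^2\;.
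$$
The symmetric exclusion process in $S'$ has spectral gap at least
$cR^{-2}$ for any number of particles \cite{luy}. By the convexity of
the Dirichlet form, it follows that
$$
E_{\mu_t}|\tilde U|\;\le\;2E_{\mu_t}\Big[E_\nu\big[\,|\tilde U|\,\big|\,
n\big]\Big]+CR^2\,\mc E_{S'}(\sqrt{f_t})\,\sup|\tilde U|\;.
$$
Call an integer $j$ typical if $(j-\alpha|S'|)^2\le8\chi|S'|\log K$.
Since $\mu_t$ is sandwiched and $\varepsilon R\to0$, Bernstein's
inequality shows that $n$ is atypical with $\mu_t$-probability at most
$K^{-3}$. For typical $j$, Stirling's formula gives $\nu(n=j)\ge
cR^{-1}K^{-4}$. Under $\nu$, the number of particles in $S'\setminus S$
is independent of $\tilde U$ and takes each value with probability at
most $C/R$. Hence $E_\nu[\,|\tilde U|\,|\,n=j]\le CK^4\|\tilde U\|$ for
typical $j$. In view of (\ref{tilde}),
\begin{equation}
\label{out}
E_{\mu_t}|U|\;\prec\;R^2\big\{K^{-3}+R^2\,\mc E_{S'}(\sqrt{f_t})
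\big\}\;.
\end{equation}

The squares $S'$ attached to the partition of unity have bounded
overlap. Add (\ref{small}) and (\ref{out}) over its $O(K^2)$ elements
and divide by $T$. Since $R^2/T\prec K^{-2}$ and $R^2\prec\tau$, this
proves the proposition. \qed

\subsection{Proof of Proposition \ref{variance}.}
Let $g=g_{t-\tau}$ and
$c_{x,y}=P_\tau^*(\xi_x\xi_y)-(P_\tau^*\xi_x)(P_\tau^*\xi_y)$. The
number of particles is conserved, so $\sum_yc_{x,y}=0$ and
$$
\Sigma_t\;=\;\sum_{x,y}g(x)g(y)\,c_{x,y}\;=\;
-\frac12\sum_{x,y}[g(x)-g(y)]^2\,c_{x,y}\;.
$$

If $|x-y|\ge5R$, then $c_{x,y}$ is negligible. Indeed, let $\phi_s$ and
$\psi_s$ be the functions given by Lemma \ref{local} for $\xi_x$ and
$\xi_y$. They depend on distant sets of sites. Hence they are
independent, and $L^*(\phi_s\psi_s)=\phi_sL^*\psi_s+\psi_sL^*\phi_s$.
It follows that $(\partial_s-L^*)(\phi_s\psi_s)$ is negligible, and so
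is $P^*_\tau(\xi_x\xi_y)-\phi_\tau\psi_\tau$. This bounds the $L^1$
norm of $c_{x,y}$ by $e^{-c\Lambda^3}$, and $c_{x,y}$ is bounded.

Divide the torus in rectangles with sides between $R$ and $2R$. Up to a
negligible function, $\Sigma_t$ is the sum, over the $O(K^2)$ pairs of
rectangles $S$, $S'$ at distance less than $5R$, of
$$
\Sigma_{S,S'}\;=\;-\frac12\sum_{x\in S,\,y\in S'}[g(x)-g(y)]^2\,
c_{x,y}\;.
$$
Subtracting a constant from $g$, we may assume that $|g|\prec RN^{-2}$
on $S\cup S'$. Expanding the square, we write $\Sigma_{S,S'}$ in terms
of three conditional covariances, those of $Y(g^j{\bf 1}_S)$ and
$Y(g^{2-j}{\bf 1}_{S'})$ for $j=0,1,2$. Hoeffding's inequality then
gives $\Sigma_{S,S'}\prec R^4N^{-4}\prec K^{-4}$.

By Lemma \ref{local}, up to a negligible function, $\Sigma_{S,S'}$
depends only on the sites of a square of side $CR$ around $S$. Let
$H_{S,S'}$ be the relative entropy of the marginals of $\mu_t$ and
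$\nu$ on this square. The squares have bounded overlap and $\nu$ is a
product measure, so $\sum H_{S,S'}\le CH(\mu_t|\nu)\le C\mc H$. By the
inequalities of Pinsker and Schwarz,
$$
E_{\mu_t}\Sigma_t-E_\nu\Sigma_t\;\prec\;K^{-4}\sum_{S,S'}
\sqrt{H_{S,S'}}\;\prec\;K^{-3}\;.
$$
This proves the proposition, and completes the proof of Theorems
\ref{main} and \ref{entropy}. \qed

\end{document}
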